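\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\HFK}{\widehat{HFK}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nov}{Nov}

\title{Cyclic covers and the commutator subgroups of alternating knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the commutator subgroup of every alternating knot group is residually torsion-free nilpotent, and is an increasing union of parafree groups. This removes, for alternating knots, the prime power hypothesis from a 1976 theorem of Mayland and Murasugi. The same conclusion holds for positive knots. As a consequence, an alternating knot has bi-orderable group whenever all roots of its Alexander polynomial are real and positive. The proof uses the sutured Floer homology of pieces of the knot's cyclic covers, and the Turaev torsion which this homology categorifies.
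\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$ of genus $g\geq 1$, and let $N$ be the commutator subgroup of $\pi_1(S^3-K)$. Write $a$ for the absolute value of the coefficient of $T^g$ in the symmetrized Alexander polynomial $\Delta_K(T)$. If $K$ is fibered, then $N$ is free. It is therefore \emph{residually torsion-free nilpotent}: each nontrivial element survives in a torsion-free nilpotent quotient. If $\Delta_K=1$, on the other hand, $N$ is perfect.

Mayland \cite{May72,May74} studied non-fibered knots by trying to write $N$ as an increasing union of \emph{parafree} groups. These are the residually nilpotent groups with the same lower central quotients as a free group \cite{Bau}. Mayland and Murasugi \cite{MM} carried this out for alternating (and pseudo-alternating) knots for which $a$ is a prime power. Johnson \cite{Joh1}, completing an argument announced by Mayland, carried it out for two-bridge knots, and he also treated certain pretzel knots \cite{Joh2}. To our knowledge, it has remained open whether $N$ is residually torsion-free nilpotent for every alternating knot. We show that it is.

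\begin{main}
If $K$ is an alternating knot or a positive knot, then $N$ is an increasing union of parafree groups, and it embeds in the free pro-$p$ group of rank $2g$ for every prime $p\nmid a$. In particular, $N$ is residually torsion-free nilpotent.
\end{main}

It follows that these knot groups are residually solvable. It also follows, by an argument of Perron--Rolfsen \cite{PR} and Linnell--Rhemtulla--Rolfsen \cite{LRR}, that they are bi-orderable when all roots of $\Delta_K$ are real and positive (Corollary \ref{cor:order}).

The proof applies to a larger class of knots.

\begin{definition}\label{def:adm}
A knot $K$ of genus $g\geq1$ is \emph{admissible} if it has a genus $g$ Seifert surface whose complement is a handlebody, and $\rk\HFK(S^3;K,g)=a$.
\end{definition}

Theorem \ref{thm:main} says that the conclusion of the Main Theorem holds for an admissible knot exactly when it has no companion of winding number zero.

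Our argument is related to an idea of Grigsby \cite{Gri}: lift $K$ to a knot $\widetilde K$ in the $n$--fold cyclic branched cover $\Sigma^n(K)$, and regard $\HFK(\Sigma^n(K);\widetilde K)$ as a categorification of a Fox determinant taken over a maximal abelian cover. In the top Alexander grading this is an invariant of $n$ consecutive fundamental domains in the infinite cyclic cover, and such pieces exhaust the space whose fundamental group is $N$. For an admissible knot, nothing cancels in the Euler characteristic. With the help of theorems of Juh\'asz and Friedl--Juh\'asz--Rasmussen, this gives two facts. The Fox determinant has one monomial in each coset of a certain lattice, and the Fox matrix is invertible over a noncommutative Novikov ring. We use the inverse matrix to extend the Fox derivatives of the Seifert surface group to the whole piece. A relation in the pro-$p$ completion is then ruled out by looking at the support of its derivative.

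Fox calculus was used to embed amalgams in free pro-$p$ groups by Jaikin-Zapirain \cite{Jai} and by Jaikin-Zapirain and Morales \cite{JM}. Their edge groups are abelian, whereas ours are free of rank $2g$. The relation between product structures and vanishing of Novikov homology goes back to Novikov and Sikorav \cite{Sik}.

Section \ref{sec:back} lists the results we need from Floer homology and describes the pieces of the cyclic covers. Section \ref{sec:torsion} proves the two facts about Fox matrices. Section \ref{sec:main} proves the Main Theorem and ends with examples.

\section{Background and conventions}\label{sec:back}

\subsection{Floer homology background}

Floer groups have integer coefficients, and $\rk$ means rank over $\mathbb{Q}$. Let $X$ be an irreducible balanced sutured manifold with connected boundary and one suture, which divides $\partial X$ into connected surfaces $R_-$ and $R_+$. The group $SFH(X)$ splits over relative Spin$^c$ structures, and these form an affine space over $H_1(X)$. We use the following results.

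\begin{itemize}
\item[(F1)] If $X$ is the exterior of a nullhomologous knot cut along a Seifert surface of genus $g$, then $SFH(X)$ is the knot Floer homology in Alexander grading $g$, the grading being defined by that surface \cite[Theorem 1.5]{Juh08}.
\item[(F2)] If $X$ is taut and is obtained by gluing $R_+(X_1)$ to $R_-(X_2)$, with $X_1$ and $X_2$ taut, then $\rk SFH(X)=\rk SFH(X_1)\cdot\rk SFH(X_2)$ \cite[Proposition 8.6]{Juh08}; see also \cite{Ni}.
\item[(F3)] The Spin$^c$--graded Euler characteristic of $SFH(X)$ is the maximal abelian torsion of $(X,R_-)$. Both are elements of $\Z[H_1(X)]$, defined up to multiplication by $\pm H_1(X)$ \cite{FJR}.
\item[(F4)] If $X$ is taut and $H_2(X)=0$, then each nonzero class in $H^1(X;\Z)$ is dual to a surface which decomposes $X$ into a taut sutured manifold $X'$, such that $SFH(X')$ is the sum of the groups $SFH(X,\mathfrak s)$ over the corresponding face of the convex hull of the support \cite[Theorem 4.11]{Juh10}.
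\item[(F5)] A taut balanced sutured manifold has $\rk SFH\geq1$, and has $\rk SFH\geq 2$ unless it is a product \cite{Juh08,Ni}.
\end{itemize}

\subsection{Handle decompositions of the cyclic covers}\label{sub:handles}

From now on $K$ is admissible, and $R$ is a Seifert surface as in Definition \ref{def:adm}, with Seifert matrix $V$. Cutting the exterior of $K$ along $R$ gives a taut sutured handlebody $M$. We have $a=|\det V|$, and $a\geq1$ by (F1) and (F5). So each of $H_1(R_\pm)$ injects in $H_1(M)$ with index $a$.

Stack $n$ copies of $M$, gluing $R_+$ of each to $R_-$ of the next, and call the result $M_n$. This is the exterior of $\widetilde K\subset\Sigma^n(K)$ cut along one lift of $R$. It is taut, since it decomposes along copies of $R$ into taut pieces. Put $B_n=\pi_1(M_n)$. Since $R$ is incompressible,
\[
B_{n+1}=B_n*_{\pi_1(R)}B_1,
\]
and $N$ is an increasing union of copies of $B_1,B_3,B_5,\ldots$.

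\begin{lemma}\label{lem:homology}
We have $H_1(M_n)\cong\Z^{2g}$, $H_2(M_n)=0$ and $|H_1(M_n,R_\pm)|=a^n$. If $p\nmid a$, then the inclusion in $M_n$ of any copy of $R$, or of any union of consecutive copies of $M$, induces an isomorphism of pro-$p$ completions of fundamental groups.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:homology}]
The Mayer--Vietoris map $H_1(R)^{n-1}\to H_1(M)^n$ is multiplication by $V-TV^t$ on vectors of polynomials of degree at most $n-2$. Since $\det(V-V^t)=\pm1$, it is injective modulo every prime. Thus $H_2(M_n)=0$ and $H_1(M_n)$ is free of rank $2g$. The pairs $(M,R_\pm)$ have homology only in degree one, of order $a$, so excision gives the third formula. It also shows that the inclusions in question induce isomorphisms on homology with $\Fp$ coefficients. The spaces are aspherical, so the last assertion follows from Stallings' theorem \cite{Sta}.
\end{proof}

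For either choice of sign, $M_n$ is obtained from $R_\pm\times I$ by attaching $1$--handles and an equal number of $2$--handles. This gives a presentation
\[
B_n=\langle \pi_1(R_\pm),x_1,\ldots,x_k\mid w_1,\ldots,w_k\rangle .
\]
The chain complex of $(M_n,R_\pm)$ over $\Z[B_n]$ has a single differential, the \emph{Fox matrix}
\[
A_\pm=\left(\partial w_i/\partial x_j\right).
\]
We write $\tau_\pm(M_n)\in\Z[H_1(M_n)]$ for the determinant of its abelianization. Thus $\tau_-(M_n)$ is the torsion in (F3), and $\tau_\pm(M_n)$ has augmentation $a^n$ up to sign.

A \emph{derivation} from a group to a left module is a map $d$ with $d(\gamma\gamma')=d(\gamma)+\gamma\, d(\gamma')$. We will use the following remark repeatedly.

\begin{lemma}\label{lem:extend}
Suppose that $A_\pm$ becomes invertible under a ring homomorphism $\Z[B_n]\to\Lambda$. Then every derivation from $\pi_1(R_\pm)$ to a left $\Lambda$--module extends uniquely to $B_n$.
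\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:extend}]
The conditions $d(w_i)=0$ form a system of linear equations for the unknowns $d(x_j)$, with matrix $A_\pm$.
\end{proof}

\subsection{Example: two twisted bands}

Let $R$ be a plumbing of two annuli with $k$ and $l$ full twists, where $k,l>0$. In suitable bases, $B_1=\langle x,y\rangle$ and $\pi_1(R_-)=\langle x^k,xy^l\rangle$. Up to a unit,
\[
\tau_-(M)=(1+x+\cdots+x^{k-1})(1+y+\cdots+y^{l-1}).
\]
The $a=kl$ monomials of this polynomial represent the cosets of $H_1(R_-)$ in $H_1(M)$, each exactly once.

\section{$\HFK(\Sigma^n(K);\widetilde K)$ and $\tau(M_n)$}\label{sec:torsion}

We now extract from Floer homology two properties of the Fox matrices. To state the second, fix a prime $p$. For a group $B$ and a homomorphism $\phi\colon B\to\Z$, the \emph{Novikov ring} $\Nov_\phi(B)$ consists of the formal sums $\sum_{\gamma\in B}c_\gamma\gamma$, with $c_\gamma\in\Fp$, which for each $j$ have only finitely many nonzero terms with $\phi(\gamma)\leq j$. We call $\phi(\gamma)$ the \emph{level} of the term $c_\gamma\gamma$.

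\begin{theorem}\label{thm:fox}
Let $K$ be admissible and $n\geq1$.
\begin{enumerate}
\item The polynomial $\tau_-(M_n)$ has exactly one monomial in each coset of $H_1(R_-)$ in $H_1(M_n)$, with coefficient $\pm1$.
\item For all $\phi\in H^1(M_n;\Z)$ outside a finite union of hyperplanes, both $A_+$ and $A_-$ are invertible over $\Nov_\phi(B_n)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:fox}(1)}

By (F1), (F2) and admissibility,
\[
\rk\HFK(\Sigma^n(K);\widetilde K,g)=\rk SFH(M_n)=a^n .
\]
The group $C=H_1(M_n)/H_1(R_-)$ also has order $a^n$. As in \cite{FJR}, we compute the image of $\tau_-(M_n)$ in $\Z[C]$. If $\chi$ is a nontrivial complex character of $C$, then $H_0(R_-;\chi)\neq0$ and $H_0(M_n;\chi)=0$. Hence $H_1(M_n,R_-;\chi)\neq0$, and $\chi$ kills $\tau_-(M_n)$. The trivial character takes the value $\pm a^n$. So the image is $\pm\sum_{c\in C}c$.

By (F3), each of the $a^n$ cosets therefore contains a Spin$^c$ structure whose Floer group has positive rank. The total rank is $a^n$, so each coset contains exactly one, and its rank is one. This proves (1). It also shows that
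\begin{equation}\label{eq:rankone}
\rk SFH(M_n,\mathfrak s)\leq1\quad\text{for every }\mathfrak s .
\end{equation}

\subsection{Proof of Theorem \ref{thm:fox}(2)}

Assume that $\phi\neq0$, and that $\phi$ does not vanish on the difference of any two distinct Spin$^c$ structures in the support of $SFH(M_n)$. Since $H_1(M_n)$ is torsion-free, this excludes finitely many hyperplanes. The face in (F4) then contains a single Spin$^c$ structure. By \eqref{eq:rankone} and (F5), $\phi$ is dual to a surface $S$ which decomposes $M_n$ into a product sutured manifold $M'$.

The preimage of $S$ cuts the universal cover of $M_n$ into pieces. Give them integer heights, increasing by one across $S$ in the positive direction. Then $\gamma\in B_n$ shifts heights by $\phi(\gamma)$. Let $X_j$ be the union of the preimage of $R_-$ with the closed pieces of height at most $j$. A piece of height $j$ covers a component of $M'$, and it meets $X_{j-1}$ in the preimage of $R_-(M')$, up to a collar. Since $M'$ is a product, $H_*(X_j,X_{j-1})=0$ for all $j$.

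Now consider relative cellular chains, with $\Fp$ coefficients, which are finite at each height and vanish at large heights. A cycle of this kind supported in $X_j$ can be moved into $X_{j-1}$ by subtracting the boundary of a finite chain of height $j$. Repeating this indefinitely exhibits the cycle as a boundary. These chains form the complex of $(M_n,R_-)$ over $\Nov_{-\phi}(B_n)$, so $A_-$ is invertible over that ring.

The same argument with heights reversed shows that $A_+$ is invertible over $\Nov_\phi(B_n)$. Our assumption on $\phi$ holds for $-\phi$ as well, which gives the remaining cases. \qed

\section{Commutator subgroups of alternating knots}\label{sec:main}

We can now state the general form of our result.

\begin{theorem}\label{thm:main}
For an admissible knot $K$, the following are equivalent.
\begin{enumerate}
\item $K$ has no nontrivial companion of winding number zero.
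\item $N$ has no subgroup isomorphic to $\Z^2$.
\item Every $B_n$ is parafree, and $N$ embeds in the free pro-$p$ group of rank $2g$ for every prime $p\nmid a$.
\item $N$ is residually torsion-free nilpotent.
\item $N$ is residually nilpotent.
\end{enumerate}
\end{theorem}

The main step is the following.

\begin{proposition}\label{prop:resp}
If $K$ is admissible, $N$ contains no $\Z^2$, and $p\nmid a$, then every $B_n$ is residually a finite $p$--group.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:resp}}

The free group $B_1$ is residually a finite $p$--group. Suppose that $B_n$ is too, and write
\[
\Pi=B_{n+1}=H*_FG,\qquad H=B_n,\quad G=B_1,\quad F=\pi_1(R).
\]
Here $R$ is both $R_+(M_n)$ and $R_-(M)$. Let $\Omega$ be the intersection of the kernels of all homomorphisms from $\Pi$ to finite $p$--groups, and put $\Gamma=\Pi/\Omega$. We must show that $\Omega=1$.

By Lemma \ref{lem:homology} and the inductive hypothesis, $G$ and $H$ inject in $\Gamma$, and we regard them as subgroups. The group $L=H_1(\Pi)$ is free abelian, so $\Pi\to L$ factors through $\Gamma$. The groups $H_1(F)$, $H_1(G)$ and $H_1(H)$ embed in $L$ as finite index subgroups $L_F$, $L_G$ and $L_H$. The Mayer--Vietoris sequence gives
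\begin{equation}\label{eq:lattice}
L_G\cap L_H=L_F .
\end{equation}

Let $A_G$ and $A_H$ be the Fox matrices of $G$ and $H$ relative to $F$, and let $\tau_G,\tau_H\in\Fp[L]$ be the determinants of their abelianizations. By Theorem \ref{thm:fox}(2) we can choose $\phi\colon L\to\Z$ so that $A_G$ is invertible over $\Nov_{\pm\phi}(G)$ and $A_H$ is invertible over $\Nov_{\pm\phi}(H)$.

Fix a basis $r_1,\ldots,r_{2g}$ of $F$. By Lemma \ref{lem:extend}, there is a unique derivation
\[
\delta\colon\Pi\to\Nov_\phi(\Gamma)^{2g}
\]
sending $r_i$ to the $i$th standard basis vector. It has two properties:
\begin{itemize}
\item If $\gamma\in G$, then $\delta(\gamma)$ is supported in $G$, since the extension to $G$ already exists over $\Nov_\phi(G)$. The same holds for $H$.
\item For all $\gamma\in\Pi$,
\begin{equation}\label{eq:fund}
\gamma-1=\sum_i\delta(\gamma)_i\,(r_i-1),
\end{equation}
since both sides are derivations and they agree on $F$.
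\end{itemize}
Let $\delta^-$ be the derivation defined in the same way using $-\phi$.

We compare $\delta$ and $\delta^-$ in finite quotients. For a finite $p$--group quotient $Q$ of $\Gamma$, put
\[
S_Q=\Fp[Q\times L][\tau_G^{-1},\tau_H^{-1}].
\]
The augmentation ideal of $\Fp[Q]$ is nilpotent. So $A_G$ is invertible over $\Fp[Q\times L][\tau_G^{-1}]$, and similarly for $A_H$. We obtain a derivation $\delta_Q\colon\Pi\to S_Q^{2g}$ sending the $r_i$ to the standard basis. The central elements $\tau_G$ and $\tau_H$ are units in $\Nov_{\pm\phi}(Q\times L)$, so $S_Q$ embeds in each of these two rings. By uniqueness, the two embeddings take $\delta_Q$ to the images of $\delta$ and of $\delta^-$.

A Novikov series has finitely many terms at each level, and some $Q$ separates them. Hence:
\begin{itemize}
\item[($*$)] If an element of $\Nov_\phi(\Gamma)$ has a nonzero term at level $j$, then so does its image in $\Nov_\phi(Q\times L)$ for some $Q$.
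\end{itemize}

\begin{lemma}\label{lem:descend}
The derivation $\delta$ vanishes on $\Omega$, and so is defined on $\Gamma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:descend}]
Let $\omega\in\Omega$, fix $Q$, and put $P_j=Q\times L/p^jL$. The elements $\tau_G$ and $\tau_H$ have nonzero augmentation because $p\nmid a$, so they are units in the local ring $\Fp[P_j]$. Thus $\gamma\mapsto(\delta_Q(\gamma),\gamma)$ gives a homomorphism from $\Pi$ to the finite $p$--group $\Fp[P_j]^{2g}\rtimes P_j$. This homomorphism kills $\omega$.

After clearing denominators, $\delta_Q(\omega)$ is therefore a vector over $\Fp[Q\times L]$ which vanishes over every $\Fp[P_j]$. So $\delta_Q(\omega)=0$. This holds for all $Q$, and ($*$) gives $\delta(\omega)=0$.
\end{proof}

The next lemma is the place where Theorem \ref{thm:fox}(1) enters.

\begin{lemma}\label{lem:intersection}
In $\Gamma$ we have $G\cap H=F$.
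\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:intersection}]
Let $\gamma\in G\cap H$. By Lemma \ref{lem:descend}, $\delta(\gamma)$ is supported in both $G$ and $H$. By \eqref{eq:lattice}, the expansion of $\delta_Q(\gamma)$ in $\Nov_\phi(Q\times L)^{2g}$ is supported in $Q\times L_F$.

Since $\gamma\in G$, the vector $\tau_G^{\,q}\,\delta_Q(\gamma)$ has finite support for some power $q$ of $p$. In characteristic $p$, the polynomial $\tau_G^{\,q}$ is obtained by raising each monomial of $\tau_G$ to the $q$th power. Multiplication by $q$ permutes $L_G/L_F$, which has order $a$. By Theorem \ref{thm:fox}(1), exactly one monomial of $\tau_G^{\,q}$ lies in $L_F$. The part of $\tau_G^{\,q}\,\delta_Q(\gamma)$ supported in $Q\times L_F$ is thus $\delta_Q(\gamma)$ times a unit monomial. It follows that $\delta_Q(\gamma)\in\Fp[Q\times L]^{2g}$.

This finite sum is also the image of $\delta^-(\gamma)$. Its levels are therefore bounded above by a constant independent of $Q$. By ($*$) the levels of $\delta(\gamma)$ are bounded above, so $\delta(\gamma)$ has finite support. Now \eqref{eq:fund} is an identity in $\Fp[\Gamma]$. Applying it to the coset $F$ in the module $\Fp[\Gamma/F]$ gives $\gamma F=F$.
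\end{proof}

The group $\Gamma$ acts on $\Nov_\phi(\Gamma)^{2g}$ by the affine maps
\[
\gamma\star\xi=\gamma\xi+\delta(\gamma).
\]

\begin{lemma}\label{lem:abelian}
The stabilizers of this action are abelian.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:abelian}]
Let $w\in\Pi$ be the commutator of two elements whose images fix $\xi$. Then $\delta(w)=(1-w)\xi$. Suppose that $w\notin\Omega$. The subgroups $U_0=\Pi$ and $U_{j+1}=U_j^p[U_j,U_j]$ have intersection $\Omega$, so $w\in U_j- U_{j+1}$ for some $j$. Take $Q=\Pi/U_j$. Then $w$ is trivial in $Q\times L$, and so $\delta_Q(w)=0$.

Sending $L$ to $1$ turns $\delta_Q$ into a derivation $\bar\delta\colon\Pi\to\Fp[Q]^{2g}$. By Lemma \ref{lem:extend}, every derivation $d$ from $\Pi$ to an $\Fp[Q]$--module satisfies $d(\gamma)=\sum_i\bar\delta(\gamma)_i\,d(r_i)$. Hence $d(w)=0$.

Apply this to the derivation which takes a loop to the class of its lift in $H_1(Y,Y_0;\Fp)$, where $Y$ is the $Q$--cover of $M_{n+1}$ and $Y_0$ is the preimage of the basepoint. The group $H_1(Y;\Fp)=U_j/U_{j+1}$ injects in $H_1(Y,Y_0;\Fp)$. So $w\in U_{j+1}$, a contradiction.
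\end{proof}

\begin{lemma}\label{lem:two}
Suppose that $\gamma\in G- F$ and $\delta(\gamma)=\alpha-\gamma\beta$, with $\alpha$ and $\beta$ supported in $F$. Then there is a nontrivial $u\in F$ such that $u'=\gamma^{-1}u\gamma$ lies in $F$, and
\[
u\star\alpha=\alpha,\qquad u'\star\beta=\beta .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:two}]
Let $y_1,\ldots,y_{2g}$ be a basis of the free group $G$. Let $D\colon G\to\Fp[G]^{2g}$ be the vector of Fox derivatives in this basis, and let $J$ be the matrix with rows $D(r_i)$. By uniqueness in Lemma \ref{lem:extend},
\[
D(\gamma)=\delta(\gamma)J=\alpha J-\gamma\beta J .
\]
The part of \eqref{eq:fund} supported in $F$ reads
\[
-1=\sum_i\alpha_i(r_i-1)=\sum_j(\alpha J)_j(y_j-1).
\]
Since $-1$ is not in the augmentation ideal of $\Fp[G]$, the vector $\alpha J$ has infinite support. But $D(\gamma)$ has finite support, so the supports of $\alpha J$ and $\gamma\beta J$ share infinitely many elements.

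These supports lie in $FE$ and $\gamma FE$, where $E$ is the finite support of $J$. Hence $Fe\cap\gamma Fe'$ is infinite for some $e,e'\in E$. If $z_1$ and $z_2$ are distinct elements of this set, then $u=z_1z_2^{-1}$ is a nontrivial element of $F\cap\gamma F\gamma^{-1}$.

Applying $\delta$ to $u\gamma=\gamma u'$ gives
\[
\delta(u)+u\alpha-\gamma u'\beta=\alpha-\gamma\beta+\gamma\,\delta(u').
\]
The parts supported in $F$ and in $\gamma F$ are the two required equations.
\end{proof}

We can now finish the proof of the proposition. Suppose that $\Omega\neq1$. The normal subgroup $\Omega$ meets $G$ and $H$ trivially, so it acts freely on the Bass--Serre tree of $\Pi$. The quotient graph therefore contains a cycle. Its vertices are the cosets in $\Gamma/G$ and $\Gamma/H$, and its edges are the cosets in $\Gamma/F$. Two distinct vertices, viewed as subsets of $\Gamma$, intersect in the union of the edges joining them.

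By Lemma \ref{lem:intersection} the graph has no multiple edges. Choose a shortest cycle. It has length $2m\geq4$, and the only edges of the graph joining its vertices are those of the cycle itself. The cycle gives a nontrivial element
\[
\omega=g_1h_1\cdots g_mh_m\in\Omega,\qquad g_i\in G- F,\quad h_i\in H- F.
\]
Put $\gamma_i=g_1h_1\cdots g_{i-1}h_{i-1}$. After a translation, the vertices of the cycle are $\gamma_iG$ and $\gamma_ig_iH$, and its edges are $\gamma_iF$ and $\gamma_ig_iF$. Lemma \ref{lem:descend} gives
\[
0=\delta(\omega)=\sum_{i=1}^m\gamma_i\,\delta(g_i)+\sum_{i=1}^m\gamma_ig_i\,\delta(h_i).
\]
Each summand is supported in the corresponding vertex. It can thus cancel only against its two neighbors, and only on the two edges it shares with them. Consequently there are vectors $\alpha_i,\beta_i$ supported in $F$, with indices modulo $m$, such that
\[
\delta(g_i)=\alpha_i-g_i\beta_i,\qquad \delta(h_i)=\beta_i-h_i\alpha_{i+1}.
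\]

Let $u_i$ and $u_i'=g_i^{-1}u_ig_i$ be given by Lemma \ref{lem:two}. The second equation says that $h_i\star\alpha_{i+1}=\beta_i$. So $u_i'$ and $h_iu_{i+1}h_i^{-1}$ both fix $\beta_i$, and they commute in $\Gamma$ by Lemma \ref{lem:abelian}. Both lie in $H$, which injects in $\Gamma$, so they commute in $\Pi$. Conjugating by $\gamma_ig_i$, we see that consecutive terms of the sequence
\begin{equation}\label{eq:chain}
u_1,\quad\gamma_2u_2\gamma_2^{-1},\quad\ldots,\quad\gamma_mu_m\gamma_m^{-1},\quad\omega u_1\omega^{-1}
\end{equation}
commute in $\Pi$.

The compact orientable manifold $M_{n+1}$ is irreducible and has nonempty boundary, and $\Pi\subset N$ contains no $\Z^2$. By Thurston's hyperbolization theorem \cite{Thu}, $\Pi$ is a torsion-free Kleinian group. In such a group without $\Z^2$ subgroups, the centralizer of a nontrivial element is the unique maximal cyclic subgroup containing it, and this subgroup is malnormal. Hence all the terms of \eqref{eq:chain} lie in one maximal cyclic subgroup, and by malnormality so does $\omega$. Some nontrivial power of $u_1$ is then a power of $\omega$, and so lies in $\Omega$. This is impossible, since the free group $F$ injects in $\Gamma$. Therefore $\Omega=1$. \qed

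\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1)$\Rightarrow$(2). A $\Z^2$ subgroup of the knot group is conjugate into a JSJ piece. It has finite index in the group of a boundary torus of that piece, or else the piece is Seifert fibered and the subgroup contains a nontrivial power of the regular fiber. The Seifert pieces are torus knot exteriors, cable spaces and composing spaces. In every case the subgroup contains a loop in the exterior of a knot $C$, equal to $K$ or to a nontrivial companion of $K$, which is homologous there to a nonzero multiple of the meridian. If this loop lies in $N$, then $C$ is a companion of winding number zero.

(2)$\Rightarrow$(3). By Proposition \ref{prop:resp}, each $B_n$ embeds in its pro-$p$ completion. By Lemma \ref{lem:homology}, the inclusions $\pi_1(R)\subset B_1\subset B_3\subset\cdots$ identify all these completions with the free pro-$p$ group of rank $2g$. So the union $N$ embeds in that group. Each $B_n$ is residually nilpotent, with $H_1(B_n)=\Z^{2g}$ and $H_2(B_n)=0$. It is therefore parafree by \cite{Sta}.

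(3)$\Rightarrow$(4)$\Rightarrow$(5). A free pro-$p$ group is residually torsion-free nilpotent, by its Magnus embedding in the units of $\Z_p\langle\langle X_1,\ldots,X_{2g}\rangle\rangle$. The second implication is immediate.

(5)$\Rightarrow$(1). The group of a nontrivial companion of winding number zero is a subgroup of $N$. It is nonabelian and all its nilpotent quotients are cyclic, so it is not residually nilpotent.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The complement of a surface produced by Seifert's algorithm is a handlebody. For alternating and positive diagrams, and more generally for homogeneous diagrams, this surface has minimal genus and is a Murasugi sum of the corresponding surfaces of special alternating links \cite{Cro}. For a non-split alternating link, the rank of the top knot Floer group is the absolute value of the leading coefficient of the Alexander polynomial \cite{OS}. This rank is multiplicative under Murasugi sums \cite{Juh08}. So is $|\det V|$, because the Seifert matrix of a Murasugi sum is block triangular. Thus all nontrivial homogeneous knots are admissible.

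A prime alternating knot is hyperbolic or a torus knot \cite{Men}, so its commutator subgroup contains no $\Z^2$. The commutator subgroup of a connected sum is the free product of those of the summands. Hence alternating knots satisfy condition (2) of Theorem \ref{thm:main}.

In the exterior of a positive knot, every closed incompressible surface contains a loop having nonzero linking number with the knot \cite{Oza}. Hence positive knots satisfy condition (1).
\end{proof}

\begin{corollary}\label{cor:order}
Let $K$ be an alternating knot, or any admissible knot satisfying the conditions of Theorem \ref{thm:main}. If all roots of $\Delta_K$ are real and positive, then $\pi_1(S^3-K)$ is bi-orderable.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:order}]
We repeat the argument of \cite{PR,LRR}. Let $N=N_1\supset N_2\supset\cdots$ be the rational lower central series. Its intersection is trivial by Theorem \ref{thm:main}. The torsion-free abelian group $N_j/N_{j+1}$ embeds in $(N_j/N_{j+1})\otimes\R$. This space is a quotient of $H_1(N;\R)^{\otimes j}$, equivariantly for conjugation by a meridian.

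The eigenvalues of the meridian on it are products of roots of $\Delta_K$, so they are real and positive. The lexicographic order in a suitable triangularizing basis is therefore invariant. Call an element of $N_j- N_{j+1}$ positive if its image in $N_j/N_{j+1}$ is positive. Call an element outside $N$ positive if it has positive linking number with $K$. The positive elements form the cone of a bi-invariant order.
\end{proof}

\subsection{Examples: a pretzel knot and tree plumbings}

The pretzel knot $P(3,3,5)$ is alternating and has $\Delta_K=10T-19+10T^{-1}$. It is not a two-bridge knot and $a=10$ is not a prime power, so neither \cite{MM} nor \cite{Joh1} applies. By the Main Theorem, its commutator subgroup embeds in the free pro-$p$ group of rank two for every $p\neq2,5$.

For examples of Corollary \ref{cor:order}, take a finite tree with a perfect matching, and color its vertices alternately black and white. Plumb unknotted annuli according to the tree, with any positive number of full twists at each black vertex and any negative number at each white vertex. The boundary is an alternating knot, with Seifert matrix
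\[
V=\begin{pmatrix}D_+&W\\0&-D_-\end{pmatrix}.
\]
Here $D_\pm$ are positive diagonal matrices, and the adjacency block $W$ is invertible because the tree has a unique perfect matching. The matrix $V-TV^t$ is singular exactly when $(1-T)^2/T$ is an eigenvalue of $D_+^{-1}WD_-^{-1}W^t$. That matrix is conjugate to a positive definite one, so all roots of $\Delta_K$ are real and positive. Every knot in this family therefore has bi-orderable group.

\end{document}
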